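\documentclass{amsart}
\usepackage{amssymb}
\usepackage{a4wide}
\newtheorem*{main}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\PP}{\mathbb P}
\newcommand{\h}{\mathbf h}
\numberwithin{equation}{section}

\begin{document}
\title{SRB measures for driven surface diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider $C^\infty$ surface diffeomorphisms driven by an arbitrary ergodic signal. Lebesgue almost every point with a positive upper Lyapunov exponent lies in the basin of an ergodic random SRB measure, and only finitely many of these measures have an exponent above a given positive number. We deduce the same conclusion, without any domination, for deterministic cascades of any number of chaotic surface diffeomorphisms.
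\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Many dynamical systems are driven by an external signal, which may be a noise, a quasi-periodic forcing or the output of another system. For a typical signal one would like to describe the statistics of Lebesgue typical orbits, at least of those which depend sensitively on the initial condition.

Let $M$ be a closed Riemannian surface with area $\Leb$. Let $\theta$ be a Borel automorphism of a Polish space $\Omega$, preserving an ergodic probability $\PP$. A \textbf{$C^r$ random diffeomorphism} is a Borel map $f:\omega\mapsto f_\omega\in\Diff^r(M)$ such that the $C^r$ norm of $f_\omega$ and the $C^1$ norm of $f_\omega^{-1}$ have integrable logarithms. For $r=\infty$ this is required for every finite $r$. We put
$$F(\omega,x)=(\theta\omega,f_\omega x),\qquad F^n(\omega,x)=(\theta^n\omega,f^n_\omega x),\qquad \chi(\omega,x)=\limsup_n\frac1n\log\|d_xf^n_\omega\|.$$
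An \emph{invariant measure} is an $F$-invariant probability with marginal $\PP$. Its basin $\mathcal B(\mu)$ is the set of points of $\Omega\times M$ whose empirical measures converge weakly to $\mu$. An ergodic invariant measure has two Lyapunov exponents $\lambda_1(\mu)\geq\lambda_2(\mu)$ along $M$. It is an \textbf{SRB measure} when $\lambda_1(\mu)>0$ and its conditional measures on the unstable manifolds in the fibres $\{\omega\}\times M$ are absolutely continuous.

Ledrappier and Young \cite{LY88} proved that a positive exponent forces the SRB property when the maps are independent and the stationary measure has a density; see also \cite{BY}. Brown and Rodriguez Hertz \cite{BRH} obtained it for non-atomic hyperbolic stationary measures on surfaces, provided the stable direction depends on the noise. Both results rely on the randomness of the signal.

For a single map, Viana \cite{Vi} conjectured that nonzero exponents Lebesgue almost everywhere yield an SRB measure. For $C^\infty$ surface diffeomorphisms, an SRB measure exists as soon as the top exponent is positive on a set of positive area. This was proved by Burguet \cite{Bu}, who also showed that the basins cover this set, and by Buzzi, Crovisier and Sarig \cite{BCS2}. Beyond surfaces there are recent negative results \cite{Non}, and the positive theorem of Ben Ovadia and Burguet \cite{BB} uses stronger notions of exponents. Their work applies to some smooth drives. It gives the existence of an SRB measure when the drive is an isometry. It describes the basins when the drive is uniformly hyperbolic and dominates fibres whose area is not expanded. They mention random dynamics as a possible application, and they leave open the finiteness of the number of measures beyond dimension two.\\

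In this paper we solve the problem for surface diffeomorphisms driven by any ergodic signal.

\begin{theorem}\label{one}
Let $f$ be a $C^\infty$ random diffeomorphism of a closed surface.
\begin{itemize}
\item For every $a>0$ there are only finitely many ergodic SRB measures with $\lambda_1>a$.
\item For $\PP\otimes\Leb$ almost every $(\omega,x)$ with $\chi(\omega,x)>0$ there is an ergodic SRB measure $\mu$ such that $(\omega,x)\in\mathcal B(\mu)$ and $\frac1n\log\|d_xf^n_\omega\|\to\lambda_1(\mu)$.
\end{itemize}
\end{theorem}

\begin{coro}\label{iff}
A $C^\infty$ random surface diffeomorphism has an ergodic SRB measure if and only if $\PP\otimes\Leb(\chi>0)>0$.
\end{coro}

Our second result is deterministic. A \textbf{cascade} is a $C^\infty$ map of a product $M_1\times\dots\times M_k$ of closed surfaces of the form
$$G(x_1,\dots,x_k)=\big(g_1(x_1),\,g_2(x_1,x_2),\dots,g_k(x_1,\dots,x_k)\big),$$
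where each $g_j$ is a diffeomorphism in its last variable. Its conditional exponents are
$$\chi_j(x)=\limsup_n\frac1n\log\left\|\frac{\partial (G^n)_j}{\partial x_j}(x)\right\|.$$

\begin{theorem}\label{two}
Let $G$ be a cascade and $a>0$. Up to a set of zero volume, $\{\min_j\chi_j>a\}$ is covered by the basins of finitely many ergodic hyperbolic SRB measures of $G$, each with $k$ positive exponents.
\end{theorem}

The couplings may be of any size, and no relation between the expansion rates of the different stages is required.

In a cascade, the signal received by a stage is not typical for an invariant measure. It is only asymptotic to a typical one. We therefore prove a statement which allows such signals, and which also holds in finite smoothness. For a sequence $\h=(h_n)_{n\ge0}$ in $\Diff^r(M)$ we let $h^n=h_{n-1}\circ\dots\circ h_0$ and $\chi_\h(y)=\limsup_n\frac1n\log\|d_yh^n\|$. We say that $\h$ is \textbf{asymptotic to $\omega$} when the $C^r$ distance between $h_n$ and $f_{\theta^n\omega}$ goes to zero exponentially fast. If $\mathrm d(h^ny,f^n_\omega x)$ also goes to zero exponentially fast, we say that $(\h,y)$ \textbf{shadows} $(\omega,x)$.

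\begin{main}
Let $r\geq2$ be an integer and let $f$ be a $C^r$ random diffeomorphism of a closed surface. Let $R(f)=\lim_n\frac1n\int\log\sup_x\|d_xf^n_\omega\|\,d\PP(\omega)$ and $a>\frac{R(f)}r$.

There are only finitely many ergodic SRB measures $\mu_1,\dots,\mu_m$, possibly none, with $\lambda_1(\mu_i)>a$. Their basins have positive $\PP\otimes\Leb$ measure.

Let $\Gamma_i$ be Borel sets with $\mu_i(\Gamma_i)=1$. Then for $\PP$-almost every $\omega$, for every $\h$ asymptotic to $\omega$, and for Lebesgue almost every $y$ with $\chi_\h(y)>a$, there is $i$ such that:
\begin{itemize}
\item $(\h,y)$ shadows a point $(\omega,x)\in\Gamma_i$,
\item $\frac1n\log\|d_yh^n\|\to\lambda_1(\mu_i)$.
\end{itemize}
\end{main}

Theorem \ref{one} and Corollary \ref{iff} follow by taking $h_n=f_{\theta^n\omega}$, $\Gamma_i=\mathcal B(\mu_i)$ and $r$ large. For a single map, $R(f)/r$ is the threshold of \cite{Bu}, and finiteness is then a consequence of the spectral decomposition of \cite{BCS1}. Our proof of finiteness uses neither periodic orbits nor homoclinic classes, which need not exist here.\\

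Let us describe the proof. We iterate a curve on which the exponent exceeds $a$, and we record the times at which a piece of its image has definite size and bounded distortion. Such \emph{geometric times} are frequent. This form of Yomdin's theory \cite{Yo} is due to Burguet \cite{Bu12,Bu}. We prove a version which produces nested partitions and tolerates unbounded norms. Averaging the pieces gives a measure $\zeta$ on a space of unstable arcs, as in \cite{ABV,BB}. Three facts are then established:
\begin{itemize}
\item the measures $\zeta$ lie in a compact set $\mathcal Z$ which depends only on $f$, $r$ and $a$;
\item for every $\zeta\in\mathcal Z$, almost every arc is typical for some SRB measure $\mu$;
\item on any curve close to such an arc, a definite proportion of the points shadow $\mu$-typical orbits, even after a small and exponentially decaying change of the maps.
\end{itemize}
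The covering property follows by considering density points, and finiteness follows from the compactness of $\mathcal Z$.\\

Section \ref{prel} fixes the notation and recalls the results we use. Geometric times are studied in Section \ref{geo}, and SRB measures are built in Section \ref{exist}. Section \ref{shad} contains the shadowing estimate. The Main Theorem is proved in Section \ref{end} and Theorem \ref{two} in Section \ref{casc}.

\section{Random diffeomorphisms}\label{prel}

Until the end of Section \ref{end} we fix $f$, $r$ and $a$ as in the Main Theorem. The letter $C$ denotes constants depending only on $M$ and $r$. The Lebesgue measure of $A\subset\mathbb R$ is written $|A|$.

\subsection{Norms}
We embed $M$ isometrically in some $\mathbb R^N$ and let $\pi$ be the nearest point projection onto $M$. The derivatives $d^sg$ of $g\in\Diff^r(M)$ are those of $g\circ\pi$ at points of $M$. They define the $C^s$ distances $\mathrm d_s$. With supremum norms, we put
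$$|g|_r=\max\big(\|dg^{-1}\|,\|dg\|,\dots,\|d^rg\|\big).$$
As $M$ is closed, $|g|_r\geq\|dg\|\geq1$. Fa\`a di Bruno's formula gives by induction
\begin{equation}\label{comp}
|g_p\circ\dots\circ g_1|_r\leq\Big(C^p\prod_i|g_i|_r\Big)^r.
\end{equation}

We call $\omega$ \emph{tempered} when $\log|f_{\theta^n\omega}|_r=o(|n|)$. Almost every $\omega$ is tempered. Composition and inversion are Lipschitz for $\mathrm d_1$, with constants polynomial in the norms $|\cdot|_2$. Hence, if $\h$ is asymptotic to a tempered $\omega$:
\begin{itemize}
\item[(A1)] $|h_n|_r\leq2|f_{\theta^n\omega}|_r$ for large $n$;
\item[(A2)] for fixed $m$, the $C^1$ distance between $h_{n+m-1}\circ\dots\circ h_n$ and $f^m_{\theta^n\omega}$ goes to zero as $n\to\infty$, and so does the $C^1$ distance between their inverses.
\end{itemize}

\subsection{Unstable manifolds and entropy}
Let $\mu$ be an ergodic invariant measure with $\lambda_1>0$. For $z=(\omega,x)$ we let $E^u(z)$ be the sum of the Oseledets spaces with positive exponent, and
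$$W^u(z)=\Big\{(\omega,y):\ \limsup_n\frac1n\log\mathrm d(f^{-n}_\omega x,f^{-n}_\omega y)<0\Big\}.$$
We use the following results, for which we also refer to the survey \cite{KL}.
\begin{itemize}
\item For $\mu$-almost every $z$, the set $W^u(z)$ is an injectively immersed manifold, locally $C^{1,1}$ and tangent to $E^u(z)$ at $z$. The backward iterates of some neighbourhood of $z$ in $W^u(z)$ have diameters going to zero. There are measurable partitions \emph{subordinate} to $W^u$, meaning that the atom of almost every $z$ is a neighbourhood of $z$ in $W^u(z)$. The SRB property refers to the conditional measures of all such partitions \cite{BL}.
\item The fibre entropy of $\mu$ is at most $\lambda_1^++\lambda_2^+$, and this holds for any ergodic invariant measure \cite{BaBo}. Equality holds if $\mu$ is an SRB measure \cite{BL}.
\end{itemize}
An ergodic SRB measure thus has positive fibre entropy. The inequality applied to $F^{-1}$ then gives
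\begin{equation}\label{hyp}
\lambda_1(\mu)>0>\lambda_2(\mu)\quad\text{for every ergodic SRB measure }\mu.
\end{equation}

\subsection{Admissible topologies}\label{topo}
A Polish topology on $\Omega$ is \textbf{admissible} when it is finer than the given one, has the same Borel sets, and makes $\theta$, $\theta^{-1}$ and $\omega\mapsto f_\omega$ continuous. Given countably many Borel sets, there is an admissible topology in which they are all open. Indeed, one first makes these sets open and $f$ continuous, and then takes the topology generated by all the translates under $\theta$ \cite[\S13]{Ke}. Basins always refer to the original topology.

\section{Geometric times}\label{geo}

The arguments of this section adapt the Reparametrization Lemma and the counting of \cite{Bu12,Bu}.

\subsection{Tame curves}
Let $\gamma$ be a $C^r$ curve in $M$ with nonvanishing derivative, defined on an interval $J$. Its \textbf{size} on $J$ is $|J|\max_J|\gamma'|$. It is \textbf{tame} on $J$ when
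$$|J|^{s-1}\max_J|\gamma^{(s)}|\leq\tfrac13\max_J|\gamma'|\qquad\text{for }s=2,\dots,r,$$
and \textbf{$\epsilon$-tame} when moreover its size is at most $\epsilon$. The case $s=2$ gives
\begin{equation}\label{dist}
\min_J|\gamma'|\geq\tfrac23\max_J|\gamma'|.
\end{equation}
It follows that both properties pass to the two halves of $J$, hence to all its dyadic subintervals. We ignore endpoints when speaking of partitions into intervals.

\subsection{Subdivision Lemma}
Let $\epsilon\leq1$, let $\gamma$ be $\epsilon$-tame on $J$ and let $g\in\Diff^r(M)$. The \textbf{children} of $J$ are the maximal dyadic intervals $I\subsetneq J$ on which $g\circ\gamma$ is $\epsilon$-tame. They form a finite partition of $J$. A child $I$ is \textbf{large} when the size of $g\circ\gamma$ on $I$ exceeds $\epsilon/3$, and \textbf{small} otherwise. We put
$$s(I)=\frac{\max_I|(g\circ\gamma)'|}{\max_J|\gamma'|}\leq\|dg\|.$$

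\begin{lem}\label{sub}
There are at most $5\|dg\|$ large children, and
$$\sum_{I\text{ small}}s(I)^{\frac1{r-1}}\leq C\,(1+\log|g|_r)^2\,\big(\|dg\|+\epsilon|g|_r\big)^{\frac1{r-1}}.$$
\end{lem}

\begin{proof}
The curve $g\circ\gamma$ has length at most $\epsilon\|dg\|$, and by (\ref{dist}) each large child accounts for more than $2\epsilon/9$. This proves the first claim.

We may assume $J=[0,1]$. Let $l=\max|\gamma'|\leq\epsilon$, $u=(g\circ\gamma)'/l$ and $A=\|dg\|+\epsilon|g|_r$. All the derivatives of $\gamma$ up to order $r$ are bounded by $l$. In Fa\`a di Bruno's formula for $(g\circ\gamma)^{(s)}$, the terms other than $dg(\gamma^{(s)})$ contain at least two of them. Therefore
$$\|u^{(s)}\|\leq C_0A\quad(0\leq s\leq r-1),\qquad |u|\geq\frac2{3|g|_r},$$
with $C_0$ depending only on $r$. In particular $g\circ\gamma$ is tame on every interval of length at most $(9C_0|g|_r^2)^{-1}$.

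Let $I$ be a small child which is not a half of $J$, and let $\hat I$ be its dyadic parent. If $g\circ\gamma$ were tame on $\hat I$, its size there would exceed $\epsilon$ by maximality, and $I$ would be large by (\ref{dist}). So $g\circ\gamma$ is not tame on $\hat I$. Thus the generation $j$ of $\hat I$ takes at most $C(1+\log|g|_r)$ values. The same holds for the power of two $t$ with $t\leq s(I)<2t$, and we have $t\leq A$. It is then enough to prove the following.\\

\emph{For given $j$ and $t\leq A$, there are at most $C(A/t)^{1/(r-1)}$ dyadic intervals $\hat I$ of generation $j$ with $\max_{\hat I}|u|\geq t$ on which $g\circ\gamma$ is not tame.}\\

Let $m\geq1$ be the least power of two with $C_0Am^{-(r-1)}\leq t/100$. Then $m\leq C(A/t)^{1/(r-1)}$, and there is nothing to prove when $2^j\leq m$. Otherwise we cut $J$ into $m$ equal blocks and show that each block $B$ contains at most $C$ of our intervals.

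Let $P$ be the Taylor polynomial of $u$ of order $r-2$ at a point of $B$. We have
\begin{equation}\label{tay}
|B|^s\max_B|(u-P)^{(s)}|\leq t/100\qquad(0\leq s\leq r-1).
\end{equation}
If $B$ contains one of our intervals, then $P\neq0$. The real polynomial $|P|^2$ then has at most $2r$ complex zeros. Let $L\geq1$ and assume that all these zeros are at distance at least $L|\hat I|$ from the centre $c$ of $\hat I\subset B$. Factoring $|P|^2$, we get $|P|\leq(3/2)^r|P(c)|$ on the interval of length $L|\hat I|$ centred at $c$. By Markov's inequality, $(L|\hat I|)^s|P^{(s)}|\leq C|P(c)|$ on this interval. We fix $L$ so large that this implies $|\hat I|^s\max_{\hat I}|P^{(s)}|\leq\frac14|P(c)|$ for $s\geq1$. When $\max_{\hat I}|u|\geq t$, we deduce from (\ref{tay}) that
$$|\hat I|^s\max_{\hat I}|u^{(s)}|\leq\Big(\frac{1.01}4+\frac1{100}\Big)\max_{\hat I}|u|\qquad(1\leq s\leq r-1),$$
so that $g\circ\gamma$ is tame on $\hat I$. The centres of our intervals in $B$ are therefore within $L2^{-j}$ of a zero of $|P|^2$. There are at most $2r(2L+1)$ of them.
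\end{proof}

\subsection{Frequency of geometric times}
We now choose our constants. For an integer $p\geq1$ and for $\epsilon\leq1\leq K$ we put, with the constants of (\ref{comp}) and Lemma \ref{sub},
$$\Lambda(\omega)=\Big((2C)^p\prod_{0\leq i<p}|f_{\theta^i\omega}|_r\Big)^r,$$
$$W(\omega)=\big(2\|df^p_\omega\|+\epsilon\Lambda(\omega)\big)^{\frac1{r-1}}\Big(C\big(1+\log\Lambda(\omega)\big)^2+\frac{5\Lambda(\omega)}K\Big).$$
We have $\int\log\Lambda\,d\PP=O(p)$. By dominated convergence and Jensen's inequality,
$$\lim_{\epsilon\to0,\ K\to\infty}\int\log W\,d\PP=\frac{pR(f)}{r-1}+o(p).$$
Since $ar>R(f)$, we may fix $p$, then $\epsilon$ and $K$, and finally $\beta\in(0,1)$, such that
\begin{equation}\label{choice}
\int\log W\,d\PP+\beta\log K<\frac{apr}{r-1}.
\end{equation}
We call $\omega$ \emph{balanced} when it is tempered and
$$\limsup_n\frac1n\sum_{k<n}\log W(\theta^{kp}\omega)\leq\int\log W\,d\PP.$$
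By the ergodic theorem for $\theta$ and $\theta^p$, for almost every $\omega$ one of the points $\theta^i\omega$, $0\leq i<p$, is balanced.

Let $\h$ be asymptotic to a balanced $\omega$, and let $\sigma$ be $\epsilon$-tame on $[0,1]$. We put $\gamma_k=h^{kp}\circ\sigma$ and $g_k=h_{kp+p-1}\circ\dots\circ h_{kp}$. Let $\mathcal P_0=\{[0,1]\}$, and let $\mathcal P_{k+1}$ consist of the children of the elements of $\mathcal P_k$, for the curve $\gamma_k$ and the map $g_k$. We write $J_k(t)$ for the element of $\mathcal P_k$ containing $t$. Then
\begin{equation}\label{nest}
\gamma_k\text{ is $\epsilon$-tame on }J_k(t)\qquad\text{and}\qquad|J_{k+1}(t)|\leq\tfrac12|J_k(t)|.
\end{equation}
An integer $k\geq1$ is a \textbf{geometric time} of $t$ when $J_k(t)$ is large. Let $N_n(t)$ be the number of geometric times of $t$ in $[1,n]$.

\begin{prop}\label{freq}
For almost every $t$ with $\limsup_n\frac1n\log|(h^n\circ\sigma)'(t)|>a$, we have $N_n(t)>\beta n$ for infinitely many $n$.
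\end{prop}

\begin{proof}
Give a child $I$ the weight $s(I)^{1/(r-1)}$ if it is small, and $s(I)^{1/(r-1)}/K$ if it is large. For large $k$ we have $|g_k|_r\leq\Lambda(\theta^{kp}\omega)$ and $\|dg_k\|\leq2\|df^p_{\theta^{kp}\omega}\|$, by (A1) and (A2). By Lemma \ref{sub}, the children of any $J\in\mathcal P_k$ then have total weight at most $W(\theta^{kp}\omega)$.

For $J\in\mathcal P_n$ let $S(J)=\max_J|\gamma_n'|$, and let $N_n(J)$ be the value of $N_n$ on $J$. The ratios $s(I)$ telescope along the ancestors of $J$. Hence, for some $D$ independent of $n$,
$$\sum_{J\in\mathcal P_n}S(J)^{\frac1{r-1}}K^{-N_n(J)}\leq D\prod_{k<n}W(\theta^{kp}\omega).$$
Moreover $|J|\leq1/S(J)$. The intervals $J\in\mathcal P_n$ with $S(J)\geq e^{apn}$ and $N_n(J)\leq\beta n$ thus have total length at most
$$D\,e^{-\frac{apr}{r-1}n}K^{\beta n}\prod_{k<n}W(\theta^{kp}\omega).$$
This is summable by (\ref{choice}), so almost every $t$ lies in only finitely many such intervals. Finally $\log|h_n|_r=o(n)$, so every $t$ as in the statement satisfies $|\gamma_n'(t)|\geq e^{apn}$ infinitely often.
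\end{proof}

\section{Construction of SRB measures}\label{exist}

In this section $\Omega$ carries an arbitrary admissible topology.

\subsection{Measures on unstable arcs}
Let $\mathcal K$ be the set of $C^1$ curves $\gamma:[0,1]\to M$ with $\epsilon/5\leq|\gamma'|\leq\epsilon$ and $\Lip(\gamma')\leq\epsilon$. It is compact in the $C^1$ topology. The set of \textbf{unstable arcs} is the closed set
$$\mathcal U=\big\{(\omega,\gamma)\in\Omega\times\mathcal K:\ \|(f_\omega^{-jp}\circ\gamma)'\|\leq\epsilon2^{-j}\text{ for all }j\geq0\big\}.$$
A finite measure $\zeta$ on $\Omega\times\mathcal K$ defines a measure $\bar\zeta$ on $\Omega\times M$ by
$$\int\phi\,d\bar\zeta=\int\!\!\int_0^1\phi(\omega,\gamma(t))\,dt\,d\zeta(\omega,\gamma).$$
We let $\mathcal Z$ be the set of measures $\zeta$ on $\mathcal U$, of mass at least $\beta$, such that $\bar\zeta\leq p\nu$ for some invariant measure $\nu$. This set does not depend on the admissible topology.

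\begin{lem}\label{compact}
Every sequence in $\mathcal Z$ has a subsequence converging weakly to an element of $\mathcal Z$.
\end{lem}

\begin{proof}
The marginals on $\Omega$ of the measures $\zeta$ and $\nu$ are at most $p\PP$, and the spaces $\mathcal K$ and $M$ are compact. Both families are therefore tight. All the conditions defining $\mathcal Z$ pass to weak limits, because $\mathcal U$ is closed and the maps $F$ and $\zeta\mapsto\bar\zeta$ are continuous.
\end{proof}

\subsection{Averaging at geometric times}
Let $\Omega_0$ be the set of $\omega$ such that $\frac1n\sum_{k<n}\delta_{\theta^k\omega}\to\PP$ and such that $\theta^i\omega$ is balanced for some $i\geq0$. It has full measure.

\begin{prop}\label{build}
Let $\omega\in\Omega_0$, let $\h$ be asymptotic to $\omega$, and let $B\subset\{\chi_\h>a\}$ be a Borel set of positive area. There is $\zeta\in\mathcal Z$ with the following properties.
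\begin{enumerate}
\item For every open set $O\subset\Omega\times\mathcal K$ with $\zeta(O)>0$, there are integers $n_j\to\infty$ and curves $c_j$ such that $(\theta^{n_j}\omega,c_j)\in O$ and $|\{t:\ c_j(t)\in h^{n_j}B\}|\to1$.
\item Let $\mu$ be an invariant measure. If $\frac1n\sum_{k<n}\delta_{(\theta^k\omega,h^ky)}\to\mu$ in the original topology for all $y\in B$, then $\bar\zeta\leq p\mu$.
\end{enumerate}
\end{prop}

\begin{proof}
After shifting the origin of time we may assume that $\omega$ is balanced. In a chart, at each point of $B$ one of the two coordinate vectors has upper exponent larger than $a$. By Fubini's theorem there is a coordinate segment $\sigma$ for which
$$A_0=\Big\{t:\ \sigma(t)\in B,\ \limsup_n\frac1n\log|(h^n\circ\sigma)'(t)|>a\Big\}$$
has positive measure. Passing to a short piece, we may assume that $\sigma$ is $\epsilon$-tame on $[0,1]$. By the theorems of Lebesgue and Egorov, there is $A\subset A_0$ with $|A|>0$ such that
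\begin{equation}\label{dens}
\frac{|A_0\cap J_k(t)|}{|J_k(t)|}\xrightarrow{k\to\infty}1\quad\text{uniformly in }t\in A.
\end{equation}
Under the hypothesis of (2) we also require the empirical measures of $\sigma(t)$ to converge uniformly in $t\in A$, for the bounded Lipschitz distance.

As in \cite{Bu}, we use the Borel--Cantelli lemma to select a common horizon. Let $A_n=\{t\in A:\ N_n(t)>\beta n\}$. By Proposition \ref{freq} we have $\sum_n|A_n|=\infty$, so $|A_n|\geq n^{-2}$ for infinitely many $n$. We consider only these $n$, and we let $m_n$ be the normalized Lebesgue measure on $A_n$.

Let $\gamma_{k,t}$ be the restriction of $\gamma_k$ to $J_k(t)$, affinely reparametrized by $[0,1]$. When $k$ is a geometric time of $t$, this curve belongs to $\mathcal K$ by (\ref{dist}). We put
$$\zeta_n=\frac1n\int\sum_{\substack{k\leq n\\ \text{geometric for }t}}\delta_{(\theta^{kp}\omega,\gamma_{k,t})}\,dm_n(t),\qquad
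\nu_n=\frac1{np}\int\sum_{k=1}^{np}\delta_{(\theta^k\omega,h^k\sigma(t))}\,dm_n(t).$$
The marginal of $\nu_n$ on $\Omega$ converges to $\PP$, and that of $\zeta_n$ is at most $p$ times as large. Both sequences are therefore tight. Along a subsequence they converge to measures $\zeta$ and $\nu$, and $\zeta$ has mass at least $\beta$. The measure $\nu$ is invariant, since $F$ is continuous and $\mathrm d_0(h_k,f_{\theta^k\omega})\to0$. Under the hypothesis of (2) we have $\nu=\mu$.

Fix $j$. By (\ref{nest}), the curve $\gamma_{k-j}$ has size at most $\epsilon2^{-j}$ on $J_k(t)$. Together with (A2) this gives
$$\|(f^{-jp}_{\theta^{kp}\omega}\circ\gamma_{k,t})'\|\leq\epsilon2^{-j}+o(1)\quad\text{as }k\to\infty,\text{ uniformly in }t.$$
Hence $\zeta$ is carried by $\mathcal U$. Property (1) follows from (\ref{dens}), because $\liminf\zeta_n(O)>0$ whereas the times $k\leq k_0$ carry a mass at most $k_0/n$.\\

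It remains to prove $\bar\zeta\leq p\nu$. We use the principle that a measure of almost full entropy is almost uniform at most scales; compare \cite{Ho}. The relative entropies
$$H_k=\sum_{J\in\mathcal P_k}m_n(J)\log\frac{m_n(J)}{|J|}$$
are nondecreasing in $k$ and lie in $[0,2\log n]$. Fix an integer $q$ and let
$$\Delta_k=\sum_{J\in\mathcal P_k}\ \sum_{I\in\mathcal P_{k+q},\,I\subset J}\Big|m_n(I)-m_n(J)\frac{|I|}{|J|}\Big|.$$
Pinsker's inequality gives $\Delta_k^2\leq2(H_{k+q}-H_k)$. Thus $\sum_{k\leq n}\Delta_k^2\leq4q\log n$, and $\frac1n\sum_{k\leq n}\Delta_k\to0$.

Let $\phi\geq0$ be bounded and Lipschitz on $\Omega\times M$, and let $\phi_k(t)=\phi(\theta^{kp}\omega,\gamma_k(t))$. By (\ref{nest}), the oscillation of $\phi_k$ on an element of $\mathcal P_{k+q}$ is at most $2^{-q}\Lip(\phi)$. Therefore
\begin{align*}
\int\phi\,d\bar\zeta_n&\leq\frac1n\sum_{k=1}^n\sum_{J\in\mathcal P_k}\frac{m_n(J)}{|J|}\int_J\phi_k(t)\,dt\\
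&\leq\frac1n\sum_{k=1}^n\Big(\int\phi_k\,dm_n+2^{-q}\Lip(\phi)+\|\phi\|_\infty\Delta_k\Big)\\
&\leq p\int\phi\,d\nu_n+2^{-q}\Lip(\phi)+o(1).
\end{align*}
We conclude by letting $n$ and then $q$ go to infinity.
\end{proof}

\subsection{The SRB property}

\begin{prop}\label{srb}
Every $\zeta\in\mathcal Z$ may be written as $\zeta=\int\zeta_\mu\,d\varpi(\mu)$, where $\varpi$-almost every $\mu$ is an ergodic SRB measure and $\zeta_\mu$ is a probability on $\mathcal U$ with $\bar\zeta_\mu\ll\mu$. For $\zeta_\mu$-almost every $(\omega,\gamma)$ and almost every $t$ we have $\gamma'(t)\in E^u(\omega,\gamma(t))$.
\end{prop}

\begin{proof}
Write $\bar\zeta=\psi\nu$ with $\nu$ invariant. Let $e(z)$ be the limit of the backward empirical measures of $z$, when it exists. The ergodic decomposition $\nu=\int\mu\,d(e_*\nu)(\mu)$ is the disintegration of $\nu$ over $e$. Almost all these components have marginal $\PP$, because $\PP$ is ergodic.

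If $(\omega,\gamma)\in\mathcal U$ and $\omega$ is tempered, then $\|(f^{-n}_\omega\circ\gamma)'\|$ decays exponentially along all integers $n$. So $e$ is defined and constant on $\zeta$-almost every arc. Let $\zeta=\int\zeta_\mu\,d\varpi(\mu)$ be the disintegration over this constant. Then
$$\int\bar\zeta_\mu\,d\varpi(\mu)=\int\psi\mu\,d(e_*\nu)(\mu),$$
and both $\bar\zeta_\mu$ and $\psi\mu$ are carried by $\{e=\mu\}$. By uniqueness of disintegrations, $\bar\zeta_\mu\ll\mu$ for $\varpi$-almost every $\mu$. We fix such a $\mu$. The tangent vectors of the arcs are exponentially contracted in the past. By Oseledets' theorem, $\lambda_1(\mu)>0$ and almost all of these vectors lie in $E^u$.

We check that $\lambda_2(\mu)\leq0$, by an argument of Le Jan \cite{LJ}. Assume the contrary, and let $\mu_\omega$ be the fibre measures of $\mu$. The unstable manifolds are open in the fibres. So there are $c>0$ and a set of $\omega$ of measure at least $c$ for which some ball of $\mu_\omega$-measure at least $c$ has backward iterates with diameters going to zero. By invariance,
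$$\PP\big\{\omega:\ \sup_y\mu_\omega(B(y,\delta))\geq c\big\}\geq c\quad\text{for every }\delta>0.$$
Hence the invariant set $\{(\omega,x):\ \mu_\omega\{x\}>0\}$ has positive measure, and therefore full measure. Its fibres are countable, so it is null for $\bar\zeta_\mu$. This contradicts $\bar\zeta_\mu\ll\mu$.

The unstable manifolds of $\mu$ are thus curves, and $\zeta_\mu$-almost every arc lies in one of them. By ergodicity, $\mu$ is equivalent to $\mu'=\sum_{n\in\mathbb Z}2^{-|n|}F^n_*\bar\zeta_\mu$. The measure $\mu'$ is an integral of measures, each carried by one unstable curve and absolutely continuous with respect to length. Consider a subordinate partition. An unstable curve contains only countably many atoms with nonempty interior, and almost every point lies in such an atom. After cutting the above measures along these atoms, $\mu'$ becomes an integral of absolutely continuous measures, each carried by a single atom. Its conditional measures are therefore absolutely continuous, and so are those of $\mu$.
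\end{proof}

\section{Shadowing of typical orbits}\label{shad}

In this section $\mu$ is an ergodic SRB measure. Its exponents satisfy $\lambda_1>0>\lambda_2$ by (\ref{hyp}).

\subsection{Lyapunov charts}
Let $\tau$ be a rational number with $0<\tau<\frac14\min(\lambda_1,-\lambda_2)$, and let $\eta=\tau/10$. We endow $\mathbb R^2$ with the maximum norm. The construction of Lyapunov norms \cite[\S4.3]{Ar} gives, on an invariant set of full measure, a Borel function $q=q_\tau\geq1$ and linear maps $L_z:\mathbb R^2\to T_xM$, for $z=(\omega,x)$, such that:
\begin{itemize}
\item $\|L_z\|\leq1$, $\ \|L_z^{-1}\|\leq q(z)$, $\ |f_\omega|_r\leq q(z)$ and $q(Fz)\leq e^\eta q(z)$;
\item $L_z$ maps the first axis onto $E^u(z)$;
\item $D_z=L_{Fz}^{-1}\circ d_xf_\omega\circ L_z$ is diagonal, and its entries $\alpha_i(z)$ satisfy $\big|\log|\alpha_i(z)|-\lambda_i\big|\leq\eta$.
\end{itemize}
We call $\Gamma$ a \textbf{typical set} for $\mu$ when it is an invariant Borel subset of $\mathcal B(\mu)$ of full measure, these objects are defined on $\Gamma$ for all $\tau$, and every point of $\Gamma$ visits each set $\{q_\tau\leq\ell\}$, $\ell\in\mathbb N$, with frequency $\mu(q_\tau\leq\ell)$. Every Borel set of full measure contains a typical set. We fix a typical set $\Gamma$.

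Let $z=(\omega,x)\in\Gamma$ with $q(z)\leq\ell$. Write $z_k=F^kz=(\theta^k\omega,x_k)$ and
$$\Phi_k=\exp_{x_k}\circ L_{z_k},\qquad Q_k=[-\rho e^{-\tau k},\rho e^{-\tau k}]^2,\qquad a_n(z)=\prod_{k<n}|\alpha_1(z_k)|.$$
Consider a sequence $\h$ with
\begin{equation}\label{close}
\mathrm d_r(h_k,f_{\theta^k\omega})\leq\delta e^{-3\tau k}\quad\text{for all }k\geq0.
\end{equation}
For $\rho$ and $\delta$ small in terms of $\ell$, the map $H_k=\Phi_{k+1}^{-1}\circ h_k\circ\Phi_k$ is defined on $Q_k$. With $q_k=\ell e^{\eta(k+1)}$ we have
$$|H_k(0)|+\|d_0H_k-D_{z_k}\|\leq Cq_k^2\,\delta e^{-3\tau k},\qquad\|d^2H_k\|\leq Cq_k^3.$$
Let $\xi>0$. Since $3\eta<\tau/2$, we may fix $\rho$, depending only on $\xi$, $\tau$ and $\ell$, such that for all $\delta\leq\rho$
\begin{equation}\label{lin}
\|dH_k-D_{z_k}\|\leq\xi e^{-\tau k/2}\ \text{ on }Q_k,\qquad|H_k(0)|\leq C'\delta e^{-2\tau k}.
\end{equation}
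Here $C'$ depends only on $\tau$ and $\ell$. The errors $\xi e^{-\tau k/2}$ are summable. Hence, for $\xi$ small in terms of $\lambda_1$, $\lambda_2$ and $\tau$, we have:
\begin{itemize}
\item[(E)] If $\|B_k-D_{z_k}\|\leq\xi e^{-\tau k/2}$ for $k<n$, then $B_{n-1}\cdots B_0$ has norm at most $2a_n(z)$, preserves the cone $\mathcal C=\{|v_2|\leq|v_1|\}$, and expands its vectors by at least $a_n(z)/2$.
\end{itemize}
This applies to the derivative along an orbit which stays in the squares $Q_k$. As the squares are convex, it also applies to the difference of two such orbits. We also require
\begin{equation}\label{xi}
e^{\lambda_2+\eta}+\xi<e^{-2\tau}\qquad\text{and}\qquad e^{\lambda_1-\eta}-\xi>1.
\end{equation}

\begin{lem}\label{expo}
If $(\h,y)$ shadows a point $z\in\Gamma$, then $\frac1n\log\|d_yh^n\|\to\lambda_1$.
\end{lem}

\begin{proof}
For small $\tau$, both $\mathrm d_r(h_n,f_{\theta^n\omega})$ and $\mathrm d(h^ny,x_n)$ are eventually less than $e^{-4\tau n}$. There is $\ell$ such that $q(z_{n_0})\leq\ell$ for arbitrarily large $n_0$. Take such an $n_0$ as the origin of time. If it is large enough, (\ref{close}) holds with $\delta=\rho$, and the orbit of $y$ stays in the sets $\Phi_k(Q_k)$. By (E), all the limit points of $\frac1n\log\|d_yh^n\|$ are within $2\eta$ of $\lambda_1$. We conclude by letting $\tau$ go to zero.
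\end{proof}

\subsection{Good curves}
Let $\omega\in\Omega$, let $\gamma:[0,1]\to M$ be a $C^1$ curve, and write $z(t)=(\omega,\gamma(t))$. For given $\tau$ and $\ell$ we put
$$T=\big\{t\in[\tfrac1\ell,1-\tfrac1\ell]:\ z(t)\in\Gamma,\ q(z(t))\leq\ell,\ \gamma'(t)\in E^u(z(t))\big\},$$
$$T_n=\{t\in T:\ q(F^nz(t))\leq\ell\}.$$
The pair $(\omega,\gamma)$ is \textbf{$(\tau,\ell)$-good} when $1/\ell\leq|\gamma'|\leq\ell$, $\Lip(\gamma')\leq\ell$ and $\limsup_n|T_n|>1/\ell$. This is a Borel condition. The Ces\`aro means of $|T_n|$ converge to $|T|\,\mu(q\leq\ell)$, because $\Gamma$ is typical. Letting $\ell$ grow, we obtain:
\begin{itemize}
\item[(G)] Let $\gamma$ be a $C^{1,1}$ curve with nonvanishing derivative. If $z(t)\in\Gamma$ and $\gamma'(t)\in E^u(z(t))$ for a set of $t$ of positive measure, then for every $\tau$ the pair $(\omega,\gamma)$ is $(\tau,\ell)$-good for large $\ell$.
\end{itemize}

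The next statement is a form of Pesin's absolute continuity theorem \cite{Pe} in which the maps are perturbed as well as the curve.

\begin{prop}\label{shadow}
For all $\tau$ and $\ell$ there is $\delta=\delta(\mu,\tau,\ell)>0$ with the following property. Let $(\omega,\gamma)$ be $(\tau,\ell)$-good, let $c$ be a curve $\delta$-close to $\gamma$ in the $C^1$ distance, and let $\h$ satisfy (\ref{close}). Then $(\h,c(s))$ shadows a point of $\Gamma$ above $\omega$ for all $s$ in a set of measure at least $1/(320\ell^5)$.
\end{prop}

\begin{proof}
We replace $T$ by a compact subset such that $|T_n|\geq1/(2\ell)$ for infinitely many $n$. For $t\in T$ we use the charts along the orbit of $z(t)$.

The vector $(\Phi_0^{-1}\circ\gamma)'(t)$ is horizontal, with norm in $[1/\ell,\ell^2]$. So there is $u\in(0,1/\ell)$, depending only on $\ell$, with the following property when $\delta\leq u$. On $[t-u,t+u]$, the curves $\Phi_0^{-1}\circ\gamma$ and $\Phi_0^{-1}\circ c$ have slope at most $1/2$ and speed in $[1/(2\ell),2\ell^2]$. We put
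$$\rho'=\min\Big(\frac u{8\ell},\frac\rho{2\ell}\Big),\qquad Q_k'=[-\rho'e^{-2\tau k},\rho'e^{-2\tau k}]^2,\qquad r_n(t)=\frac{\rho'e^{-2\tau n}}{a_n(z(t))},$$
and we take $\delta$ much smaller than $\rho'$.\\

\emph{First step: intervals following $z(t)$.} We construct nested intervals $I_n(t)\subset[t-\frac u2,t+\frac u2]$ such that $\Phi_n^{-1}h^nc(I_n(t))$ lies in $Q'_n$ and joins its two vertical sides. For $n=0$ this is possible by the bounds on slope and speed, since $|\Phi_0^{-1}c(t)|\leq C\ell\delta$.

Assume that $I_n(t)$ is built. By (\ref{lin}) and (\ref{xi}), for $\delta$ small independently of $n$, the second coordinate on $H_n(Q_n')$ is at most $\rho'e^{-2\tau(n+1)}$ in absolute value. For the same reason, the two vertical sides of $Q_n'$ are sent on opposite sides of $Q'_{n+1}$. A subinterval of $I_n(t)$ therefore has the required property at time $n+1$.

By (E) and $\|L_z\|\leq1$ we get
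\begin{equation}\label{length}
|I_n(t)|\geq\frac{r_n(t)}{2\ell^2},
\end{equation}
\begin{equation}\label{follow}
\mathrm d\big(h^kc(s),f^k_\omega\gamma(t)\big)\leq\rho'e^{-2\tau k}\quad\text{for }s\in I_n(t)\text{ and }k\leq n.
\end{equation}

\emph{Second step: separation.} Let $t\in T_n$ and $t'\in T$, and assume that $I_n(t)$ meets $I_n(t')$. We claim that
\begin{equation}\label{sep}
|t-t'|\leq8\ell^2r_n(t).
\end{equation}
In the charts of $z(t)$, let $w_k=\Phi_k^{-1}f^k_\omega\gamma(t')$. By (\ref{follow}) for $t$ and $t'$, we have $|w_k|\leq2q(F^kz(t))\rho'e^{-2\tau k}$ for $k\leq n$. In particular $w_k\in Q_k$. As $|t-t'|\leq u$, the vector $w_0$ lies in $\mathcal C$ and $|w_0|\geq|t-t'|/(2\ell)$. We apply (E) to the unperturbed maps and to the orbits of $w_0$ and $0$. Since $t\in T_n$, we obtain
$$\frac{a_n(z(t))\,|t-t'|}{4\ell}\leq|w_n|\leq2\ell\rho'e^{-2\tau n},$$
which is (\ref{sep}).\\

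\emph{Last step: covering.} The closed intervals of radius $8\ell^2r_n(t)$ centred at the points $t\in T_n$ cover $T_n$. By Vitali's lemma, some disjoint subfamily has total length at least $|T_n|/5$. By (\ref{sep}) the corresponding intervals $I_n(t)$ are disjoint. By (\ref{length}) their union $E_n$ has measure at least $|T_n|/(160\ell^4)$. Hence $\limsup_nE_n$ has measure at least $1/(320\ell^5)$.

A point $s$ of this set lies in $I_n(t_n)$ for infinitely many $n$, with $t_n\in T$. If $t\in T$ is a limit point of these $t_n$, then the inequality in (\ref{follow}) holds for all $k$. Thus $(\h,c(s))$ shadows $z(t)\in\Gamma$.
\end{proof}

\begin{coro}\label{phys}
For almost every $\omega$, the set of $y$ with $(\omega,y)\in\mathcal B(\mu)$ and $\chi(\omega,y)=\lambda_1(\mu)$ has positive area. In particular there are at most countably many ergodic SRB measures.
\end{coro}

\begin{proof}
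By the SRB property and (G), for almost every $\omega$ some piece $\gamma$ of an unstable manifold is good. Take a smooth curve very close to $\gamma$ in the $C^1$ distance, together with its small normal translates. These curves are all $\delta$-close to $\gamma$, and they form a local diffeomorphism from a rectangle to $M$. We apply Proposition \ref{shadow} to each of them with $h_n=f_{\theta^n\omega}$. The shadowing points lie in $\mathcal B(\mu)$, and they have exponent $\lambda_1(\mu)$ by Lemma \ref{expo}. Fubini's theorem gives the first claim. The second follows because the basins are disjoint.
\end{proof}

\section{Proof of the Main Theorem}\label{end}

The basins have positive measure by Corollary \ref{phys}. For each of the countably many ergodic SRB measures $\mu$ we fix an arbitrary typical set $\Gamma_\mu$.

\subsection{A countable family of boxes}
Fix a countable base of the topology of $\mathcal K$. Consider $\mu$, $\tau$, $\ell$ and a basic open set $V$ of diameter less than $\delta(\mu,\tau,\ell)$. The set
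$$\{\omega:\ (\omega,\gamma)\text{ is $(\tau,\ell)$-good for $\Gamma_\mu$, for some }\gamma\in V\}$$
is analytic, so it contains a Borel set $\Omega'$ of the same $\PP$-measure. We call $\Omega'\times V$ a \textbf{box} of type $(\mu,\tau,\ell)$. The conclusion of Proposition \ref{shadow} holds for every pair $(\omega,c)$ in this box.

There are countably many boxes. By Section \ref{topo} we may choose an admissible topology in which they are all open. We use this topology from now on, and $\Omega_0$ is the corresponding set of full measure.

\begin{lem}\label{box}
For every $\zeta\in\mathcal Z$ and $\tau_0>0$, some box of type $(\mu,\tau,\ell)$ with $\tau<\tau_0$ has positive $\zeta$-measure.
\end{lem}

\begin{proof}
By Corollary \ref{phys}, the decomposition in Proposition \ref{srb} is a countable sum. Let $\mu$ have positive weight in it, and let $\tau<\tau_0$ be allowed for $\mu$. As $\bar\zeta_\mu\ll\mu$, property (G) shows that $\zeta_\mu$-almost every arc is $(\tau,\ell)$-good for some $\ell$. The marginal of $\zeta$ on $\Omega$ is at most $p\PP$. So the boxes of types $(\mu,\tau,\ell)$, $\ell\in\mathbb N$, cover $\zeta_\mu$-almost every arc.
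\end{proof}

\subsection{Finiteness}
Assume that there are infinitely many distinct ergodic SRB measures $\mu_j$ with $\lambda_1(\mu_j)>a$. For each $j$ we choose $\omega\in\Omega_0$ as in Corollary \ref{phys}. We apply Proposition \ref{build} to $h_n=f_{\theta^n\omega}$ and to the set of positive area given by that corollary. This yields $\zeta_j\in\mathcal Z$ with $\bar\zeta_j\leq p\mu_j$. Thus, on $\zeta_j$-almost every arc, almost every point lies in $\mathcal B(\mu_j)$.

By Lemma \ref{compact} we may assume that $\zeta_j\to\zeta\in\mathcal Z$. By Lemma \ref{box} there is a box $O$, of some type $(\mu,\tau,\ell)$, with $\zeta(O)>0$. Since $O$ is open, $\zeta_j(O)>0$ for all large $j$. On the other hand, Proposition \ref{shadow} with unperturbed maps shows that every arc in $O$ meets $\mathcal B(\mu)$ in a set of positive length. Hence $\mu_j=\mu$ for all large $j$, which is a contradiction.

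\subsection{Covering by the basins}
Let $\mu_1,\dots,\mu_m$ be the ergodic SRB measures with $\lambda_1>a$. We now take the typical sets so that $\Gamma_{\mu_i}\subset\Gamma_i$, and we define the boxes and $\Omega_0$ accordingly.

Let $\omega\in\Omega_0$ and let $\h$ be asymptotic to $\omega$. Let $Y$ be the set of $y$ such that $(\h,y)$ shadows a point of $\bigcup_\mu\Gamma_\mu$ above $\omega$. It is analytic, hence Lebesgue measurable. We claim that $\{\chi_\h>a\}\setminus Y$ has zero area.

If not, it contains a Borel set $B$ of positive area. Let $\zeta\in\mathcal Z$ be given by Proposition \ref{build}. Choose $\tau_0>0$ such that $\mathrm d_r(h_n,f_{\theta^n\omega})\leq e^{-3\tau_0n}$ for large $n$. By Lemma \ref{box}, there is a box $O$ of type $(\mu,\tau,\ell)$ with $\tau<\tau_0$ and $\zeta(O)>0$. We obtain times $n_j\to\infty$ and curves $c_j$ with
$$(\theta^{n_j}\omega,c_j)\in O\qquad\text{and}\qquad|\{t:\ c_j(t)\in h^{n_j}B\}|\to1.$$
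For large $j$, the shifted sequence $(h_{n_j+k})_{k\geq0}$ satisfies (\ref{close}) at $\theta^{n_j}\omega$, with $\delta=\delta(\mu,\tau,\ell)$. By Proposition \ref{shadow} and the invariance of $\Gamma_\mu$,
$$|\{t:\ c_j(t)\in h^{n_j}Y\}|\geq\frac1{320\ell^5}.$$
For large $j$ this contradicts $B\cap Y=\emptyset$, and the claim is proved.

So for almost every $y$ with $\chi_\h(y)>a$, the pair $(\h,y)$ shadows a point of some $\Gamma_\mu$. By Lemma \ref{expo}, $\frac1n\log\|d_yh^n\|$ converges to $\lambda_1(\mu)$. Thus $\lambda_1(\mu)>a$, and $\mu$ is one of the $\mu_i$. This completes the proof of the Main Theorem. \qed

\section{Cascades}\label{casc}

Let $S$ be a $C^\infty$ diffeomorphism of a closed manifold $X$. For a Borel set $\Gamma\subset X$, we let $W^s(\Gamma)$ be the set of points whose forward orbit approaches that of a point of $\Gamma$ exponentially fast. This set is analytic. We say that an ergodic measure $\PP$ \textbf{captures} a Borel set $B\subset X$ when, for every Borel set $\Gamma$ with $\PP(\Gamma)=1$, Lebesgue almost every point of $B$ lies in $W^s(\Gamma)$. Almost every point of $B$ is then in the basin of $\PP$.

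For instance, an ergodic invariant volume captures $X$. The next proposition shows that capture is inherited by chaotic surface extensions.

\begin{prop}\label{ext}
Let $F(v,x)=(Sv,f_vx)$ be a $C^\infty$ diffeomorphism of $X\times M$. Assume that $\PP$ captures $B$, and let $a>0$. Up to zero volume, the set
$$\hat B=\Big\{(v,x)\in B\times M:\ \limsup_n\frac1n\log\|d_xf^n_v\|>a\Big\}$$
is a finite union of Borel sets, each captured by an ergodic SRB measure of the random diffeomorphism $f$ over $(X,S,\PP)$.
\end{prop}

\begin{proof}
Choose $r\geq2$ with $a>R(f)/r$, and let $\mu_1,\dots,\mu_m$ be given by the Main Theorem. Let $\Gamma_i\subset\mathcal B(\mu_i)$ be any Borel sets with $\mu_i(\Gamma_i)=1$. Let $\Omega_0\subset X$ be a Borel set of full $\PP$-measure on which the conclusion of the Main Theorem holds.

Lebesgue almost every $v\in B$ lies in $W^s(\{\omega\})$ for some $\omega\in\Omega_0$. The map $v\mapsto f_v$ is Lipschitz for $\mathrm d_r$, so the sequence $(f_{S^nv})_n$ is asymptotic to $\omega$. By the Main Theorem and Fubini's theorem, almost every point of $\hat B$ lies in $\bigcup_iW^s(\Gamma_i)$. Now $W^s(\Gamma_i)\subset\mathcal B(\mu_i)$, and the basins are disjoint. Hence the sets $\hat B\cap\mathcal B(\mu_i)$ cover $\hat B$ up to zero volume. As $\Gamma_i$ was arbitrary, $\mu_i$ captures $\hat B\cap\mathcal B(\mu_i)$.
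\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
Let $G_j$ be the map induced by $G$ on the first $j$ factors, with $G_0$ the identity of a point. We show by induction on $j$ that $\{\chi_1>a,\dots,\chi_j>a\}$ is, up to zero volume, a finite union of Borel sets, each captured by an ergodic measure of $G_j$ with the following properties: it has $j$ positive and $j$ negative exponents, and its entropy is the sum of the positive ones.

This is trivial for $j=0$. To pass from $j$ to $j+1$, we apply Proposition \ref{ext} with $S=G_j$ and $F=G_{j+1}$ to each of the finitely many measures $\PP$ already obtained. Let $\mu$ be one of the resulting measures. The derivative of $G_{j+1}$ is block triangular. So the exponents of $\mu$ are those of $\PP$ together with the fibre exponents $\lambda_1(\mu)>0>\lambda_2(\mu)$. The fibre entropy of $\mu$ is $\lambda_1(\mu)$, and the Abramov--Rokhlin formula gives
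$$h_\mu(G_{j+1})=h_\PP(G_j)+\lambda_1(\mu).$$
This completes the induction.

For $j=k$ we obtain finitely many ergodic hyperbolic measures whose basins cover $\{\min_j\chi_j>a\}$ up to zero volume, and whose entropy is the sum of their positive exponents. By \cite{LY85}, this equality means that they are SRB measures of $G$.
\end{proof}

\end{document}
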